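# The Riesz transform on intrinsic Lipschitz graphs in Heisenberg groups: a characterization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the intrinsic Lipschitz graphs of codimension one in $\mathbb H^n$ on which the Riesz transform is $L^2$-bounded. In $\mathbb H^1$ it is bounded if and only if the vertical oscillation coefficients of Fässler and Orponen, or equivalently the vertical $\beta$-numbers, satisfy a Carleson condition with exponent $2$. No larger exponent suffices. For $n\ge2$ it is bounded on every such graph. The Lipschitz constant is not assumed to be small.

## 1. Introduction

Let $\mathbb H^n=\mathbb R^{2n}\times\mathbb R$, with points $p=(z,t)$, $z=(x,y)$, and product
$$(z,t)(z',t')=\big(z+z',\,t+t'+\tfrac12(x\cdot y'-y\cdot x')\big).$$
Put $m=2n+1$, $\delta_r(z,t)=(rz,r^2t)$, $\|p\|=(|z|^4+16t^2)^{1/4}$ and $d(p,q)=\|q^{-1}p\|$. Balls, Lipschitz constants and Hausdorff measures refer to $d$. The horizontal gradient is $\nabla=(X_1,\dots,X_{2n})$, where $X_af(p)=\frac{d}{ds}f(p\cdot(se_a,0))|_{s=0}$.

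Let $W=\{x_1=0\}$. For $\phi:W\to\mathbb R$ put
$$\Phi(w)=w\cdot(\phi(w)e_1,0),\qquad \Gamma=\Phi(W),\qquad \Omega=\{w\cdot(se_1,0):s>\phi(w)\}.$$
We call $\Gamma$ an *intrinsic Lipschitz graph* if, for some $\lambda<1$,
$$|x_1(p)-x_1(q)|\le\lambda\, d(p,q)\qquad(p,q\in\Gamma).\tag{1.1}$$
Up to rotations, this is equivalent to the definition in [FO]. Let $\mu$ be the push-forward under $\Phi$ of Lebesgue measure on $W$. It is comparable to $\mathcal H^m|_\Gamma$, and either measure may be used in the theorems below.

A kernel $K\in C^\infty(\mathbb H^n\setminus\{0\})$ is *admissible* if $|\partial_z^I\partial_t^lK(p)|\le C_{I,l}\|p\|^{-m-|I|-2l}$ for all $I,l$, and either $K(-z,t)\equiv-K(z,t)$ or $K(-z,-t)\equiv-K(z,t)$. It is *bounded on* $\Gamma$ if the operators
$$f\mapsto\int_{d(p,q)>\varepsilon}K(q^{-1}p)f(q)\,d\mu(q)$$
are bounded on $L^2(\mu)$ uniformly in $\varepsilon>0$. The *Riesz transform* $\mathcal R$ has the admissible kernel $\nabla G$, where $G=\|\cdot\|^{-2n}$ is a multiple of the fundamental solution of the sub-Laplacian.

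For $p\in\Gamma$ and $r>0$ define
$$\operatorname{osc}(p,r)=\frac1{r^{m+2}}\int_0^r\!\!\int_{B(p,r)}|1_\Omega(q)-1_\Omega(q\cdot(0,s^2))|\,dq\,ds,$$
$$\beta(p,r)=\inf_P\frac1{r^{m+1}}\int_{B(p,r)}\operatorname{dist}(q,P)\,d\mu(q),$$
where $P$ ranges over vertical hyperplanes. Both functions are bounded. A function $a\ge0$ on $\Gamma\times(0,\infty)$ *satisfies* $\mathrm{Car}(\eta)$ if
$$[a]_\eta:=\sup_{p_0\in\Gamma,\,R>0}\frac1{R^m}\int_{B(p_0,R)}\int_0^Ra(p,r)^\eta\,\frac{dr}r\,d\mu(p)<\infty.$$

### Previous results

- Fässler and Orponen [FO] proved that $\mathcal R$ is bounded on $\Gamma\subset\mathbb H^1$ if $\sup_{p\in\Gamma}\int_0^\infty\operatorname{osc}(p,r)\,dr/r<\infty$. This hypothesis implies $\mathrm{Car}(1)$, hence $\mathrm{Car}(2)$. Their Question 3 asks for which $\eta\ge1$, if any, $\mathrm{Car}(\eta)$ suffices.
- General kernels were treated on Lipschitz flags [FO2], and on intrinsic $C^{1,\alpha}$ graphs with compact support or decay at infinity [CFO2, CLZ]. The paper [CLZ] covers all $\mathbb H^n$.
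- Chousionis, Li and Young proved that $\beta$ always satisfies $\mathrm{Car}(2)$ if $n\ge2$ [CLY1], and $\mathrm{Car}(4)$ if $n=1$ [CLY3]. In [CLY2] they constructed intrinsic Lipschitz graphs in $\mathbb H^1$ on which $\mathcal R$ is unbounded, and asked whether $\mathrm{Car}(2)$ for $\beta$ implies boundedness.
- Hoffman and Jaye [HJ] proved that boundedness of *all* kernels in a comparable class implies $\mathrm{Car}(2)$ for $\beta$, even for general Ahlfors regular measures. In parabolic space, Hoffman [H] obtained the analogous conclusion from the Riesz transform alone, for graphs with small Lipschitz constant.

### New results

**Theorem A.** For an intrinsic Lipschitz graph $\Gamma\subset\mathbb H^1$, the following are equivalent.

1. $\mathcal R$ is bounded on $\Gamma$.
2. $\operatorname{osc}$ satisfies $\mathrm{Car}(2)$.
3. $\beta$ satisfies $\mathrm{Car}(2)$.
4. Every admissible kernel is bounded on $\Gamma$.

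**Theorem B.** If $n\ge2$, every admissible kernel, and in particular $\mathcal R$, is bounded on every intrinsic Lipschitz graph in $\mathbb H^n$.

**Theorem C.** There is an intrinsic Lipschitz graph in $\mathbb H^1$ on which $\operatorname{osc}$ satisfies $\mathrm{Car}(\eta)$ for all $\eta>2$ and $\mathcal R$ is unbounded.

So the answer to Question 3 of [FO] is exactly $1\le\eta\le2$, and the question from [CLY2] has a positive answer.

By [CLZ, Theorem 1.3], if a nonzero measure has growth of order $m$, its support has locally finite $\mathcal H^m$ measure, and its Riesz transform is $L^2$-bounded, then its support is not removable for Lipschitz harmonic functions. Applying this to $\mu|_E$ gives the following.

**Corollary.** For $n\ge2$, no closed subset $E$ of an intrinsic Lipschitz graph in $\mathbb H^n$ with $\mathcal H^{2n+1}(E)>0$ is removable for Lipschitz harmonic functions.

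The proof of boundedness compares $\mu$ with flat measures, following Tolsa [T]. The additional difficulty is that $\nabla G$ is not antisymmetric. We handle its symmetric part by integrating by parts in $t$, after removing several moments of the kernel by a form of Richardson extrapolation. The converse uses a blow-up in the spirit of Jaye, Nazarov and Tolsa [JNT] and of [HJ]. As in [H], it uses only the antisymmetric part of the kernel. The linearization of that part at a plane turns out to have a positive symbol.

## 2. Preliminaries

Implicit constants may depend on $n$ and $\lambda$. We write $\langle f,g\rangle=\int fg\,d\mu$.

### Quoted results

The following facts are standard; see [FSS, CMPS] and [FO, §§2, 4].

**(G1)** $\Gamma=\partial\Omega$, and $\mu(B(p,r))\approx r^m$ for $p\in\Gamma$, $r>0$.

**(G2)** There is $c_0\in(0,1)$ such that, for $p\in\Gamma$ and $r>0$, the ball $B(p\cdot(re_1,0),c_0r)$ lies in $\Omega$ and $B(p\cdot(-re_1,0),c_0r)$ misses $\Omega$.

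**(G3)** If $n=1$, there is $b$ with $\|b\|_{L^\infty(\mu)}\lesssim1$ and $\int\psi b\,d\mu=-\int_\Omega X_2\psi$ for compactly supported Euclidean Lipschitz $\psi$. (The function $-b$ is the intrinsic gradient.)

We also use four theorems.

**(Q1)** If $n\ge2$, then $[\beta]_2\lesssim1$ [CLY1].

**(Q2)** If $n=1$ and $\varepsilon>0$, the indicator function of $\{\beta>\varepsilon\}$ satisfies $\mathrm{Car}(1)$ [CFO1]. This also follows from [CLY3].

**(Q3)** For $n=1$ and some fixed $\lambda<1$, there are smooth compactly supported $\phi$ satisfying (1.1) with $[\beta]_2$ arbitrarily large [CLY2, Theorem 1.2 and the construction proving it]. This is used only for Theorem C.

**(Q4)** The $T1$ theorem on Ahlfors regular spaces [DJS, Ch]. Let $T$ have a standard Calderón–Zygmund kernel, with $T1,T^*1\in\mathrm{BMO}(\mu)$. Suppose $|\langle Tf,g\rangle|\lesssim\mu(B)$ for normalized Hölder bumps $f,g$ on each ball $B$. Then $T$ is $L^2(\mu)$-bounded, with norm controlled by these data.

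### Flatness coefficients

The map $(w,s)\mapsto w\cdot(se_1,0)$ preserves Lebesgue measure. Integrating along the lines $w\cdot(\mathbb Re_1,0)$ gives
$$\int\psi\,d\mu=-\int_\Omega X_1\psi\tag{2.1}$$
for compactly supported Lipschitz $\psi$. In particular, $\mu$ transforms naturally under left translations and dilations. These maps preserve (1.1), and we use them freely to normalize balls. By (1.1) and the triangle inequality, for $p\in\Gamma$,
$$w\cdot(\mathbb Re_1,0)\text{ meets }B(p,r)\ \Longrightarrow\ \Phi(w)\in B(p,C_0r),\qquad C_0=\tfrac2{1-\lambda}.\tag{2.2}$$

A *height function* is a function $\ell(z,t)=e\cdot z-c$ with $|e|=1$. Then $\nabla\ell=e$, and $|\ell|$ is the distance to $\{\ell=0\}$. Define
$$\alpha(p,r)=\min_\ell\, r^{-m-1}\big|(\Omega\,\triangle\,\{\ell>0\})\cap B(p,r)\big|\lesssim1.$$
Fix a minimizer $\ell_{p,r}$ with $|\ell_{p,r}(p)|\le r$. Let $\sigma_{p,r}$ be $e_1\cdot\nabla\ell_{p,r}$ times Euclidean surface measure $dS$ on $\{\ell_{p,r}=0\}$.

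**Lemma 1.** Let $p\in\Gamma$ and $r>0$. Write $\alpha,\ell,\sigma$ for the objects attached to $(p,r)$.

(a) If $\psi$ is Lipschitz and vanishes outside $B(p,r)$, then $|\int\psi\,d(\mu-\sigma)|\le\alpha r^{m+1}\operatorname{Lip}\psi$.

(b) We have $\int_{B(p,r/2)}|\ell|\,d\mu\lesssim\alpha r^{m+1}$, and $|\ell|\lesssim\alpha^{1/(m+1)}r$ on $\Gamma\cap B(p,r/4)$.

(c) If $q\in\Gamma$, $B(p,r)\subset B(q,s)$ and $s\le Ar$, then
$$\alpha+r^{-1}|\ell(p)-\ell_{q,s}(p)|+|\nabla\ell-\nabla\ell_{q,s}|\lesssim_A\alpha(q,s).$$

(d) With $C_1=2C_0$, we have $\beta(p,r/2)\lesssim\alpha\lesssim\beta(p,C_1r)$.

*Proof.* Take $p=0$ and $r=1$.

(a) Subtract $\int\psi\,d\sigma=-\int_{\{\ell>0\}}X_1\psi$ from (2.1).

(b) For the first claim, apply (a) to $|\ell|$ times a cutoff. If $q\in\Gamma\cap B(0,1/4)$ and $h=|\ell(q)|$, then $|\ell|\ge h/2$ on $B(q,h/8)\subset B(0,1/2)$. Hence $h^{m+1}\lesssim\alpha$.

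(c) Put $\varepsilon=\alpha(q,s)$ and $\ell'=\ell_{q,s}$. Clearly $\alpha\le A^{m+1}\varepsilon$. We may assume $\varepsilon$ is small, so $|\ell(0)|\le1/4$ by (b). Regard $\{\ell>0\}$ and $\{\ell'>0\}$ as half-spaces in $\mathbb R^{2n}$. Their symmetric difference in $\{|z|<1/2\}$ has measure $O(\varepsilon)$.

If $\ell(z_0)=0$ and $|z_0|\le3/8$, the first half-space bisects the Euclidean ball of radius $1/8$ about $z_0$. Therefore $|\ell'(z_0)|\lesssim\varepsilon$ for all such $z_0$. It follows that the coefficients of $\ell'$ are within $O(\varepsilon)$ of those of $\ell$ or $-\ell$. The small symmetric difference excludes $-\ell$.

(d) The first inequality follows from (b). For the second, we may assume $\beta(0,C_1)$ is small. Let $\ell'$ be a height function of an optimal plane, with $e=\nabla\ell'$ and $e\cdot e_1\ge0$. As in (b), $|\ell'|<c_0/10$ on $\Gamma\cap B(0,2)$.

We claim $e\cdot e_1\ge c_0/4$. Otherwise $\ell'>c_0/10$ at both points $(\pm e_1,0)\cdot(c_0e/2,0)$. The Euclidean segment joining them lies in the convex set $B(0,2)$, so it misses $\Gamma$. This contradicts (G2).

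Each line $w\cdot(\mathbb Re_1,0)$ meets $\Omega\triangle\{\ell'>0\}$ in a segment of length $|\ell'(\Phi(w))|/(e\cdot e_1)$. Integrate in $w$ and use (2.2). ∎

For bounded $a$, replacing $a(p,r)$ by $a(p,Cr)$ does not affect $\mathrm{Car}(\eta)$. Lemma 1(d) gives
$$1+[\alpha]_2\approx1+[\beta]_2.\tag{2.3}$$

### A square function

A *$(p,r)$-atom* is a function $\psi$ vanishing outside $B(p,r)$, with $\operatorname{Lip}\psi\le1/r$ and $\int\psi\,d\mu=0$. As in Wilson's intrinsic square function [W], put
$$\gamma_f(p,r)=\sup\{r^{-m}|\langle f,\psi\rangle|:\psi\text{ is a }(p,r)\text{-atom}\}.$$
Let $\mathcal N_j$ be a family of balls $Q=B(p_Q,2^j)$ whose centres form a maximal $2^j$-separated subset of $\Gamma$. Write $AQ=B(p_Q,A2^j)$.

**Lemma 2.** For $A\ge1$,
$$\sum_j\sum_{Q\in\mathcal N_j}\gamma_f(p_Q,A2^j)^2\,2^{jm}\lesssim_A\|f\|_2^2,\qquad\int\!\!\int_0^\infty\gamma_f^2\,\frac{dr}r\,d\mu\lesssim\|f\|_2^2.$$

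*Proof.* Choose any $(p_Q,A2^j)$-atoms $\psi_Q$, and put $u_Q=2^{-jm/2}\psi_Q$. Let $Q\in\mathcal N_j$ and $S\in\mathcal N_k$ with $j\le k$. The cancellation of $\psi_Q$ gives $|\langle u_Q,u_S\rangle|\lesssim_A2^{(j-k)(1+m/2)}$, and the product vanishes unless $AQ$ meets $AS$. By Schur's test with weights $2^{jm/2}$, the Gram matrix is bounded on $\ell^2$. Hence $\sum_Q|\langle f,u_Q\rangle|^2\lesssim_A\|f\|_2^2$, which is the first estimate. The second follows because $\gamma_f(p,r)\lesssim\gamma_f(p_Q,2^{j+1})$ for $p\in Q\cap\Gamma$ and $2^{j-1}<r\le2^j$. ∎

## 3. The square Carleson condition implies boundedness

In this section $n\ge1$ and $[\alpha]_2<\infty$. Constants may depend on $[\alpha]_2$.

Put $DK=2^mK\circ\delta_2$. Call a family of smooth functions *bounded* if its members are supported in the closed unit ball and their derivatives of each order are uniformly bounded. We consider two types of families $(\kappa_j)_{j\in\mathbb Z}$.

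- **Type I:** $(\kappa_j)$ is bounded and $\kappa_j(p^{-1})=-\kappa_j(p)$.
- **Type II:** $\kappa_j=\partial_tM_j$, where $(M_j)$ is bounded.

Both types are preserved by the substitution $p\mapsto p^{-1}$. Put
$$k_j=D^{-j}\kappa_j,\qquad T_jf(p)=\int k_j(q^{-1}p)f(q)\,d\mu(q).$$
The kernel of $T_j$ vanishes for $d(p,q)\ge2^j$. It has size $O(2^{-jm})$ and is $O(2^{-j(m+1)})$-Lipschitz in each variable.

**Proposition 3.** For either type, $\|\sum_{j\in J}T_j\|_{L^2(\mu)\to L^2(\mu)}\lesssim1$ for all finite $J\subset\mathbb Z$. The constant depends on the family only through its derivative bounds.

*Proof.* **Step 1: removing moments.** For a unit vector $e$ let $F_e[\kappa](s)=\int_{\{e\cdot z=s\}}\kappa\,dS$. If $\ell$ is a height function with gradient $e$, a change of variables gives
$$\int_{\{\ell=0\}}\kappa(q^{-1}p)\,dS(q)=F_e[\kappa](\ell(p)),\qquad\int_{\{\ell=0\}}\kappa(q^{-1}p)\,dS(p)=F_e[\kappa](-\ell(q)).\tag{3.1}$$
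We claim that it suffices to treat families satisfying, uniformly in $j$ and $e$,
$$\begin{aligned}&\text{Type I:}&&|F_e[\kappa_j](s)|\lesssim|s|^{2m+2}\quad\text{and}\quad F_e[z\kappa_j](0)=0;\\&\text{Type II:}&&|F_e[M_j](s)|\lesssim s^2.\end{aligned}\tag{3.2}$$

Consider the polynomial
$$\Pi(\zeta)=\prod_{-2\le l\le2m+1,\ l\ne0}(\zeta-2^l).$$
The family $(\Pi(D)\kappa_j)$ has the same type as $(\kappa_j)$. We have
$$F_e[D\kappa](s)=F_e[\kappa](2s),\qquad F_e[zD\kappa](0)=\tfrac12F_e[z\kappa](0),\qquad D\partial_tM=\partial_t(\tfrac14DM).$$
In type I, applying $\Pi(D)$ therefore multiplies $F_e[\kappa]^{(l)}(0)$ by $\Pi(2^l)$, and $F_e[z\kappa](0)$ by $\Pi(1/2)$. Also $F_e[\kappa](0)=0$ by oddness. In type II, it multiplies $F_e[M](0)$ by $\Pi(1/4)$, and $F_e[M]'(0)$ by $\Pi(1/2)$. By Taylor's theorem, $(\Pi(D)\kappa_j)$ satisfies (3.2).

Since $\Pi$ has no zero on the unit circle, $1/\Pi(\zeta)=\sum_{l\in\mathbb Z}c_l\zeta^l$ there, with $\sum|c_l|<\infty$. For $K=\sum_{j\in J}D^{-j}\kappa_j$ we get
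$$K=\sum_{l\in\mathbb Z}c_l\sum_{j\in J}D^{l-j}\big(\Pi(D)\kappa_j\big).$$
This identity holds with absolute convergence in operator norm, because every $D^lK$ defines an operator of norm $O(\#J)$. After shifting indices, each inner sum is of the form in the proposition and satisfies (3.2). This proves the claim. We assume (3.2) from now on.

**Step 2: reduction to a testing estimate.** Set $T_j=0$ for $j\notin J$, and $T=\sum T_j$. It suffices to prove
$$\int_{B(p_0,2^k)}\Big|\sum_{j\le k}T_j1\Big|\,d\mu\lesssim2^{km}\qquad(p_0\in\Gamma,\ k\in\mathbb Z).\tag{3.3}$$
Indeed, $T$ has a standard kernel, uniformly in $J$. The function $\sum_{j>k}T_j1$ is $O(2^{-k})$-Lipschitz, so (3.3) bounds $T1$ in BMO. The same argument applies to $T^*$: by the substitution $p\mapsto p^{-1}$, its family has the same type and satisfies (3.2). If $f$ is a normalized Hölder bump on $B(p_0,2^k)$, then $Tf=f\sum_{j\le k}T_j1+O(1)$ on that ball. So (3.3) also gives weak boundedness, and (Q4) applies.

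By scaling take $k=0$. Fix $f$ supported in $B(p_0,1)$ with $|f|\le1$. We must bound $\sum_{j\le0}\langle T_j1,f\rangle$.

For each $j\le0$ choose smooth functions $\theta_Q\ge0$, $Q\in\mathcal N_j$, supported in $4Q$, such that $\theta_Q\gtrsim1$ on $Q$, $|\nabla^i\theta_Q|\lesssim_i2^{-ij}$, and $\sum_Q\theta_Q=1$ on the open $2^{j+1}$-neighbourhood of $\Gamma$. Let $\alpha_Q,\ell_Q,\sigma_Q,\gamma_Q$ denote $\alpha,\ell,\sigma,\gamma_f$ for the ball $100Q$. Put
$$f_Q=\frac{\langle f,\theta_Q\rangle}{\langle1,\theta_Q\rangle},\qquad P_jf=\sum_{Q\in\mathcal N_j}f_Q\theta_Q.$$
The difference of two normalized weights is a multiple of an atom. Hence
$$|f_Q-f_S|\lesssim\gamma_Q\qquad\text{if }Q\in\mathcal N_j,\ S\in\mathcal N_j\cup\mathcal N_{j+1},\ 4Q\cap4S\neq\emptyset.\tag{3.4}$$
Only balls centred in $B(p_0,100)$ contribute below. Summing over those $Q\in\mathcal N_j$, put
$$a_j^2=\sum_Q\alpha_Q^22^{jm},\qquad g_j^2=\sum_Q\gamma_Q^22^{jm}.$$
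By the Carleson condition, Lemma 1(c) and Lemma 2,
$$\sum_{j\le0}(a_j^2+g_j^2)\lesssim1.\tag{3.5}$$

**Step 3: the term $f-P_jf$.** For $Q\in\mathcal N_j$ let $v_Q(p)=\int k_j(q^{-1}p)\,d(\mu-\sigma_Q)(q)$. Lemma 1(a) gives $|v_Q|+2^j|\nabla v_Q|\lesssim\alpha_Q$ on $4Q$.

In type II we have $T_j1=v_Q$. In type I, (3.1), (3.2) and Lemma 1(b) give
$$|T_j1-v_Q|\lesssim(2^{-j}|\ell_Q|)^{2m+2}\lesssim\alpha_Q^2\quad\text{on }\Gamma\cap4Q.$$
If $\bar v_Q$ is the average of $v_Q$ with respect to $\theta_Q\mu$, then
$$|\langle v_Q,\theta_Q(f-f_Q)\rangle|=|\langle\theta_Q(v_Q-\bar v_Q),f\rangle|\lesssim\alpha_Q\gamma_Q2^{jm}.$$
Since $f-P_jf=\sum\theta_Q(f-f_Q)$ on $\Gamma$, we obtain
$$|\langle T_j1,f-P_jf\rangle|\lesssim a_jg_j+a_j^2.$$
This is summable by (3.5). It remains to bound $\sum_{j\le0}|\langle T_j1,P_jf\rangle|$.

**Step 4: type II.** We show that $|\langle T_j1,P_jf\rangle|\lesssim a_jg_j+a_j^2$. Rescale so that $2^j=1$. Put $\psi=P_jf$ and
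$$U(p)=\int M_j(q^{-1}p)\,d\mu(q),\qquad U_Q(p)=\int M_j(q^{-1}p)\,d\sigma_Q(q),\qquad V_Q=U-U_Q.$$
These functions have the following properties.

- By (3.1) and (3.2), $U_Q$ is independent of $t$ and $|U_Q|\lesssim\ell_Q^2$. In particular $T_j1=\partial_tU=\partial_tV_Q$.
- By Lemma 1(a), $V_Q$, $\partial_tV_Q$ and their horizontal gradients are $O(\alpha_Q)$ on $4Q$.
- We have $|\psi|+|\nabla\psi|\lesssim1$. Since $\sum\theta_S=1$ near $\operatorname{supp}U$, (3.4) gives $|\partial_t\psi|\lesssim\gamma_Q$ on $4Q\cap\operatorname{supp}U$.

Each $\sigma_Q$ is invariant under translation in $t$, so we can integrate by parts:
$$\begin{aligned}\langle T_j1,\psi\rangle={}&\sum_Q\int\theta_Q\psi\,\partial_tV_Q\,d(\mu-\sigma_Q)-\sum_Q\int\theta_Q(\partial_t\psi)U\,d\sigma_Q\\&-\sum_{Q,S}\int\theta_S(\partial_t\theta_Q)\psi U\,d\sigma_Q.\end{aligned}$$
Here $Q$ and $S$ range over $\mathcal N_j$. The terms of the first sum are $O(\alpha_Q^2)$ by Lemma 1(a). Those of the second are $O(\alpha_Q\gamma_Q)$, because $U=V_Q$ on $\operatorname{supp}\sigma_Q$.

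In the third sum write $U=U_S+V_S$. Since $\sum_Q\partial_t\theta_Q=0$ on $\Gamma$, that sum equals
$$\sum_{Q,S}\int\theta_S(\partial_t\theta_Q)\psi U_S\,d\sigma_Q+\sum_{Q,S}\int\theta_S(\partial_t\theta_Q)\psi V_S\,d(\sigma_Q-\mu).$$
Only pairs with $4Q\cap4S\ne\emptyset$ occur. Compare both $\ell_Q$ and $\ell_S$ with $\ell_{p_Q,1}$ using Lemma 1(c). This gives $|\ell_S|\lesssim\alpha_Q+\alpha_S$ on $4Q\cap\{\ell_Q=0\}$. Thus the terms containing $U_S$ are $O(\alpha_Q^2+\alpha_S^2)$. Those containing $V_S$ are $O(\alpha_Q\alpha_S)$ by Lemma 1(a). Each ball has boundedly many neighbours, so the required estimate follows.

**Step 5: type I.** Let $j\le k\le0$ and $S\in\mathcal N_k$. Let $u$ be smooth and supported in $4S$, with $|\nabla^iu|\le2^{-ik}$ for $i=0,1,2$. We claim that
$$|\langle T_j1,u\rangle|\lesssim2^{j-k}\Big(\alpha_S2^{km}+\sum_{Q\in\mathcal N_j,\ Q\cap4S\ne\emptyset}\alpha_Q2^{jm}\Big).\tag{3.6}$$
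Rescale so that $k=0$, and write $\rho=2^j$. Define
$$E(p,q)=u(p)-u(q)-\nabla u(q)\cdot(z(p)-z(q)),$$
$$\Lambda(\mu_1,\mu_2)=\iint k_j(q^{-1}p)E(p,q)\,d\mu_1(p)\,d\mu_2(q),\qquad Z(q)=\int(zk_j)(q^{-1}p)\,d\mu(p).$$
Antisymmetry gives
$$2\langle T_j1,u\rangle=\Lambda(\mu,\mu)+\int\nabla u\cdot Z\,d\mu.$$

We have $|\nabla_pE|+|\nabla_qE|\lesssim d(p,q)$. Integration along a horizontal geodesic gives $|E|\lesssim d(p,q)^2$. So the horizontal gradients of the integrand of $\Lambda$ are $O(\rho^{1-m})1_{\{d(p,q)\le\rho\}}$. Integrating in one variable against $\mu$ or $\sigma_S$ therefore gives an $O(\rho)$-Lipschitz function of the other variable, supported in $6S$.

By (3.1) and (3.2), each of the three terms of $E$ contributes zero to $\Lambda(\sigma_S,\sigma_S)$. Lemma 1(a) now gives
$$|\Lambda(\mu,\mu)|\le|\Lambda(\mu-\sigma_S,\mu)|+|\Lambda(\sigma_S,\mu-\sigma_S)|\lesssim\rho\,\alpha_S.$$
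On $Q\in\mathcal N_j$, compare $\mu$ with $\sigma_Q$ in the definition of $Z$, and use $F_e[z\kappa_j](0)=0$. This gives $|Z|\lesssim\rho\alpha_Q+|\ell_Q|$. By Lemma 1(b), $\int_Q|Z|\,d\mu\lesssim\alpha_Q\rho^{m+1}$. This proves (3.6).

On $\Gamma$ we have the telescoping expansion
$$P_jf=P_0f+\sum_{k=j}^{-1}\sum_{S\in\mathcal N_k}u_S,\qquad u_S=\theta_S\sum_{S'\in\mathcal N_{k+1}}(f_S-f_{S'})\theta_{S'}.$$
By (3.4), $u_S$ is $O(\gamma_S)$ times a function allowed in (3.6). Also $P_0f$ is a sum of $O(1)$ bounded multiples of such functions with $k=0$. By Cauchy–Schwarz,
$$|\langle T_j1,P_jf\rangle|\lesssim2^j+\sum_{k=j}^{-1}2^{j-k}g_k(a_k+a_j).$$
The sum over $j\le0$ is bounded by (3.5) and Young's inequality. ∎

**Corollary 4.** For any $n\ge1$, if $[\beta]_2<\infty$, then every admissible kernel is bounded on $\Gamma$.

*Proof.* By (2.3), Proposition 3 applies. Fix a smooth nonincreasing function $\omega$ equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Put
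$$\omega_j(p)=\omega(2^{-j}\|p\|)-\omega(2^{1-j}\|p\|)\ge0.\tag{3.7}$$
Write $K=K^-+K^+$, where $K^\pm(p)=\frac12(K(p)\pm K(p^{-1}))$. The family $D^j(\omega_jK^-)$ has type I.

Under either symmetry assumption, $K^+$ is odd in $t$. So $\kappa_j=D^j(\omega_jK^+)$ has integral zero on each vertical line. It has type II, with $M_j(z,t)=\int_{-\infty}^t\kappa_j(z,s)\,ds$.

Thus the kernels $\sum_{j=j_0}^{j_1}\omega_jK$ define uniformly bounded operators. Let $j_1\to\infty$. For $2^{j_0}\approx\varepsilon$, the resulting operator differs from the $\varepsilon$-truncation by at most a constant times the Hardy–Littlewood maximal operator of $\mu$. ∎

Corollary 4 and (Q1) prove **Theorem B**. Corollary 4 also proves (3)⇒(4) in Theorem A, and (4)⇒(1) is immediate. From now on $n=1$ and $m=3$.

## 4. Vertical oscillation controls flatness

**Lemma 5.** With $b$ as in (G3),
$$\operatorname{osc}(p,r)\lesssim\alpha(p,3r),\qquad\alpha(p,r)\lesssim\operatorname{osc}(p,Cr)+\gamma_b(p,Cr).$$

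*Proof.* As observed in [FO], the first estimate holds because vertical half-spaces are invariant under translation in $t$.

For the second, take $p=0$ and $r=1$. Use the coordinates $(x,y,u)\mapsto(0,y,u)\cdot(x,0,0)$. In these coordinates $\Omega=\{x>\phi(y,u)\}$, $X_2=\partial_y+x\partial_u$, and vertical translations act only on $u$. With $I=(-1,1)$ we have $B(0,1)\subset\mathbb R\times I^2$. By (2.2), $|\phi|\lesssim1$ on $I^2$.

Fix $\theta\in C_c^\infty(I)$ with integral $1$, and set $g(y)=\int\phi(y,u)\theta(u)\,du$. Substituting $u'=u+s^2$, we find
$$\int_{I^2}|\phi-g|\lesssim\int_I\iint_{-1<u<u'<1}|\phi(y,u)-\phi(y,u')|\,du\,du'\,dy\lesssim\operatorname{osc}(0,C).\tag{4.1}$$

Let $|v|\le1$ on $I$, with $\int_Iv=\int_Iyv=0$. Then $\xi(y)=\int_{-1}^yv$, extended by zero outside $I$, is Lipschitz and has integral zero. Let $\zeta$ be a smooth cutoff equal to $1$ on a fixed interval containing $\phi(I^2)$. Then $\psi=\zeta(x)\xi(y)\theta(u)$ is a bounded multiple of a $(0,C)$-atom. Integrating first in $x$ in (G3) gives
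$$\langle b,\psi\rangle=\int_{I^2}\Big(\phi\,\xi'\theta+\frac{\phi^2}2\xi\theta'\Big)=\int_Igv+\frac12\int_{I^2}(\phi^2-g^2)\xi\theta'.$$
By (4.1), $|\int_Igv|\lesssim\gamma_b(0,C)+\operatorname{osc}(0,C)$. By duality, the same quantity bounds $\int_I|g-a-a'y|\,dy$ for some $a,a'\in\mathbb R$. Combine this with (4.1), and use the half-space $\{x>a+a'y\}$ in the definition of $\alpha$. ∎

Lemma 2, applied to $b1_{B(p_0,2R)}$, gives $[\gamma_b]_2\lesssim1$. Hence
$$1+[\operatorname{osc}]_2\approx1+[\alpha]_2\approx1+[\beta]_2.\tag{4.2}$$
This proves (2)⇔(3) in Theorem A.

## 5. Boundedness implies the square Carleson condition

A direct computation gives
$$\nabla G(p)=-2\|p\|^{-6}\big(x|z|^2-4yt,\ y|z|^2+4xt\big).$$
Therefore
$$\nabla G(p)-(\nabla G)(p^{-1})=-4zL(p),\qquad L(p)=\frac{|z|^2}{\|p\|^6}.\tag{5.1}$$
The function $L$ is even, nonnegative and homogeneous of degree $-4$. With $\omega_j$ from (3.7), put $L_j=\omega_jL$ and
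$$A_j(p)=\int(z(p)-z(q))L_j(q^{-1}p)\,d\mu(q)\in\mathbb R^2.$$
For a $(p,r)$-atom $\psi$,
$$|\langle A_j,\psi\rangle|\lesssim r^3\min(2^j/r,\ r/2^j).\tag{5.2}$$
For $2^j\le r$ this follows by antisymmetrizing the double integral. For $2^j>r$ it follows from $\operatorname{Lip}A_j\lesssim2^{-j}$. We can therefore define the bounded function
$$\tau(p,r)=\sup\Big\{r^{-3}\Big|\sum_{j\in\mathbb Z}\langle A_j,\psi\rangle\Big|:\psi\text{ is a }(p,r)\text{-atom}\Big\}.$$

**Lemma 6.** If $\mathcal R$ is bounded on $\Gamma$, then $[\tau]_2<\infty$.

*Proof.* The truncations of $\mathcal R$ and their adjoints are uniformly bounded. By (5.1), so are the truncations of $zL$. The same holds for the kernels $\sum_{j=j_0}^{j_1}zL_j$, which are differences of averages of these truncations.

Fix $B=B(p_0,R)$ with $p_0\in\Gamma$. Applying these operators to $1_{3B}$ shows that the functions $1_{2B}\sum_{2^{-N}\le2^j\le R}A_j$ have $L^2(\mu)$ norm $O(R^{3/2})$. Let $F$ be a weak subsequential limit as $N\to\infty$. For $p\in B\cap\Gamma$ and $r\le R$, (5.2) gives $\tau(p,r)\le\gamma_F(p,r)+Cr/R$. Apply Lemma 2 to the components of $F$. ∎

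For integers $i,j\ge0$ let $\alpha_{ij}(p,r)$ be the $\mu$-average of $\alpha(\cdot,2^{i-j}r)$ over $B(p,2^ir)$. Put
$$\alpha^\sharp=\sum_{i,j\ge0}2^{-(i+j)/2}\alpha_{ij}.$$

**Proposition 7.** For each $\varepsilon>0$ there is $M=M(\varepsilon,\lambda)\ge1$ such that $\alpha(p,Mr)\le M^{-5}$ implies
$$\alpha(p,r)\le\varepsilon\,\alpha^\sharp(p,r)+M^5\tau(p,Mr).$$

*Proof.* Suppose not. After normalizing, we have graphs $\Gamma_\nu\ni0$, $\nu=1,2,\dots$, with the same $\lambda$, such that
$$\alpha_\nu(0,\nu)\le\nu^{-5},\qquad\alpha_\nu(0,1)>\varepsilon\Delta_\nu+\nu^5\tau_\nu(0,\nu),\qquad\Delta_\nu:=\alpha_\nu^\sharp(0,1).\tag{5.3}$$

**Step 1: bounds for the normalized height.** We omit $\nu$ in this step. By the definition of $\Delta$,
$$\frac1{\mu(B(0,2^i))}\int_{B(0,2^i)}\alpha(q,2^l)\,d\mu(q)\le2^{i-l/2}\Delta\qquad(i\ge0,\ l\le i).\tag{5.4}$$
With Lemma 1(c), this gives $\alpha(0,2^i)\lesssim2^{i/2}\Delta$ for $i\ge0$. In particular, (5.3) implies $\Delta>0$ and $\tau(0,\nu)\lesssim\nu^{-5}\Delta$.

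Put $h=\ell_{0,1}/\Delta$. We claim that, for $R\ge1\ge\rho>0$,
$$\int_{B(0,R)}|h|\,d\mu\lesssim R^{9/2},\tag{5.5}$$
$$\int_{B(0,R)}\int_{B(p,\rho)}|h(p)-h(q)|\,d\mu(q)\,d\mu(p)\lesssim_R\rho^{7/2}.\tag{5.6}$$
We may assume $R$ and $\rho$ are powers of $2$. Applying Lemma 1(c) at consecutive scales gives $|\ell_{0,1}-\ell_{0,2R}|\lesssim R^{3/2}\Delta$ on $B(0,R)$. Together with Lemma 1(b), this proves (5.5).

For $p'\in\Gamma\cap B(0,2R)$ put $\Sigma(p')=\sum_{4\rho\le2^l\le4R}\alpha(p',2^l)$. Apply Lemma 1(c) along the chain
$$B(p',4\rho)\subset B(p',8\rho)\subset\dots\subset B(p',4R)\supset B(0,1).$$
This gives $|\nabla\ell_{0,1}-\nabla\ell_{p',4\rho}|\lesssim_R\Sigma(p')$. By Lemma 1(b),
$$\iint_{B(p',2\rho)^2}|\ell_{0,1}(p)-\ell_{0,1}(q)|\,d\mu(p)\,d\mu(q)\lesssim_R\rho^7\Sigma(p').$$
Integrate over $p'\in B(0,2R)$. Each pair $(p,q)$ in (5.6) is counted for a set of $p'$ of measure $\gtrsim\rho^3$. By (5.4), $\int_{B(0,2R)}\Sigma\,d\mu\lesssim_R\rho^{-1/2}\Delta$. This proves (5.6).

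**Step 2: the limit.** We pass to subsequences without comment. Weak convergence is tested against compactly supported continuous functions.

By (5.3) and Lemma 1(a), $\mu_\nu-\sigma^\nu_{0,\nu}\to0$ weakly. By Lemma 1(b), $|\ell^\nu_{0,\nu}|\lesssim\nu^{-1/4}$ on $\Gamma_\nu\cap B(0,\nu/4)$. Hence there is a plane $P=\{e\cdot z=0\}$, $|e|=1$, such that
$$\mu_\nu\to\mu_\infty=c\,dS|_P,$$
and $\Gamma_\nu$ lies, on bounded sets, in shrinking neighbourhoods of $P$. By (G1), $c>0$.

Since $\alpha_\nu(0,1)\le\nu^4\alpha_\nu(0,\nu)\to0$, Lemma 1(b) shows that the limit of $\ell^\nu_{0,1}$ vanishes on $P$. Changing the sign of $e$ if necessary, $e^\nu:=\nabla\ell^\nu_{0,1}\to e$.

By (5.5), $h_\nu\mu_\nu$ converges weakly to a signed Radon measure $\varrho$ on $P$, with
$$|\varrho|(B(0,R))\lesssim R^{9/2}\qquad(R\ge1).\tag{5.7}$$
In the coordinates $w=(s,t)$, $s=e^\perp\cdot z$, the subgroup $P$ is $(\mathbb R^2,+)$, and $L(w)=s^2(s^4+16t^2)^{-3/2}$.

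**Step 3: the linearized equation.** For a Schwartz function $g$ on $P$ with integral zero, put
$$\mathcal L_jg(w)=\int_P(g(w)-g(w'))L_j(w-w')\,dw'.$$
Use the evenness of $L_j$ and Taylor's theorem for $j\le0$, and the cancellation of $g$ for $j>0$. This gives
$$|\mathcal L_jg(w)|\lesssim\begin{cases}2^j(1+\|w\|)^{-6},&j\le0,\\2^{-j}(1+\|w\|)^{-6}+2^{-5j}(1+2^{-j}\|w\|)^{-6},&j>0,\end{cases}$$
with constants bounded by a Schwartz seminorm of $g$. By (5.7), $\int|\mathcal L_jg|\,d|\varrho|\lesssim2^{-|j|/2}$. We claim that
$$\sum_j\int\mathcal L_jg\,d\varrho=0.\tag{5.8}$$

By density we may assume $g\in C_c^\infty(P)$. Extend $g$ to $\psi\in C_c^\infty(\mathbb H^1)$. Fix $0\le\theta\in C_c^\infty(\mathbb H^1)$ with $\theta(0)>0$. Choose $c_\nu\to0$ so that $\psi_\nu=\psi-c_\nu\theta$ has $\mu_\nu$-integral zero. Let $I_{\nu,j}=\Delta_\nu^{-1}\,e^\nu\cdot\int A_j^\nu\psi_\nu\,d\mu_\nu$.

For large $\nu$, the function $\psi_\nu$ is $O(\nu)$ times a $(0,\nu)$-atom. Hence
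$$\Big|\sum_jI_{\nu,j}\Big|\lesssim\frac{\nu^4\tau_\nu(0,\nu)}{\Delta_\nu}\lesssim\frac1\nu.$$
Since $L_j$ is even,
$$\begin{aligned}I_{\nu,j}&=\frac12\iint(h_\nu(p)-h_\nu(q))(\psi_\nu(p)-\psi_\nu(q))L_j(q^{-1}p)\,d\mu_\nu(q)\,d\mu_\nu(p)\\&=\int h_\nu(p)\Big[\int(\psi_\nu(p)-\psi_\nu(q))L_j(q^{-1}p)\,d\mu_\nu(q)\Big]d\mu_\nu(p).\end{aligned}$$
For $j\le0$, the first expression and (5.6) give $|I_{\nu,j}|\lesssim2^j2^{-4j}2^{7j/2}=2^{j/2}$. For $j>0$, the cancellation of $\psi_\nu$ bounds the bracket by a constant times
$$2^{-j}|\psi_\nu(p)|+2^{-5j}1_{B(0,C2^j)}(p).$$
So (5.5) gives $|I_{\nu,j}|\lesssim2^{-j/2}$. These constants depend on $g$ but not on $\nu$.

For fixed $j$, the brackets are equicontinuous and supported in a fixed compact set. They converge uniformly to a function equal to $c\mathcal L_jg$ on $P$. Hence $I_{\nu,j}\to c\int\mathcal L_jg\,d\varrho$. Dominated convergence in $j$ proves (5.8).

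**Step 4: a Liouville theorem.** The symbol of $\sum_j\mathcal L_j$ is
$$\mathfrak m(\xi)=\sum_j\int_P(1-\cos(\xi\cdot w))L_j(w)\,dw.$$
This series converges in $C^\infty_{\rm loc}(\mathbb R^2\setminus\{0\})$. Indeed, for $j\le0$ its terms and their derivatives are locally $O(2^j)$. For $j>0$ use $\widehat{L_j}(\xi)=2^{-j}\widehat{L_0}(2^j\xi_1,4^j\xi_2)$. Since $L>0$ almost everywhere on $P$, we have $\mathfrak m(\xi)>0$ for $\xi\ne0$.

Let $\hat f\in C_c^\infty(\mathbb R^2\setminus\{0\})$, and apply (5.8) with $\hat g=\hat f/\mathfrak m$. This gives $\int f\,d\varrho=0$. Thus the tempered distribution $\hat\varrho$ is supported at the origin, and $\varrho$ has a polynomial density.

Give $s$ degree $1$ and $t$ degree $2$. The absolute value of a polynomial of degree $l$ has integral $\approx R^{3+l}$ over $P\cap B(0,R)$ for large $R$. So (5.7) forces
$$\varrho=(a+a's)\mu_\infty\qquad\text{for some }a,a'\in\mathbb R.$$

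**Step 5: the contradiction.** Put $v_\nu=h_\nu-a-a'e^\perp\cdot z$. Then $v_\nu\mu_\nu\to0$ weakly, with locally bounded total variation, and $v_\nu$ satisfies (5.6).

For $p\in\Gamma_\nu$, let $v_\nu^\rho(p)$ be the average of $v_\nu$ with respect to $(1-d(p,q)/\rho)_+\,d\mu_\nu(q)$. For fixed $\rho$, weak convergence and equicontinuity of these weights give $v_\nu^\rho\to0$ uniformly on $\Gamma_\nu\cap B(0,C_1)$. By (5.6),
$$\int_{B(0,C_1)}|v_\nu-v_\nu^\rho|\,d\mu_\nu\lesssim\rho^{1/2}.$$
Letting $\nu\to\infty$ and then $\rho\to0$, we obtain $\int_{B(0,C_1)}|v_\nu|\,d\mu_\nu\to0$.

Now $\Delta_\nu v_\nu$ is an affine function of $z$ whose gradient has $e$-component $e\cdot e^\nu\to1$. Using its zero set as a competitor gives $\beta_\nu(0,C_1)=o(\Delta_\nu)$. By Lemma 1(d), $\alpha_\nu(0,1)=o(\Delta_\nu)$. This contradicts (5.3). ∎

**Proof of (1)⇒(3) in Theorem A.** For $N\ge1$ define
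$$\|a\|_N^2=\sup_{p_0\in\Gamma,\,R>0}R^{-3}\int_{B(p_0,R)}\int_{2^{-N}R}^Ra^2\,\frac{dr}r\,d\mu.$$
Since $\alpha$ is bounded, $\|\alpha\|_N<\infty$.

Consider this integral for $a=\alpha_{ij}$. The scales $r\ge2^{-i}R$ and $r\le2^{j-N}R$ contribute $O((i+j)R^3)$. At the remaining scales, $2^{i-j}r\in(2^{-N}R,R)$, and Jensen's inequality and Fubini's theorem give
$$\int_{B(p_0,R)}\alpha_{ij}(p,r)^2\,d\mu(p)\lesssim\int_{B(p_0,2R)}\alpha(q,2^{i-j}r)^2\,d\mu(q).$$
Cover $\Gamma\cap B(p_0,2R)$ by boundedly many balls of radius $R$ centred on $\Gamma$. We get $\|\alpha_{ij}\|_N\lesssim\|\alpha\|_N+\sqrt{i+j}$. Hence
$$\|\alpha^\sharp\|_N\le C_2(\|\alpha\|_N+1),$$
with $C_2$ independent of $N$.

Apply Proposition 7 with $\varepsilon=1/(2C_2)$. For all $(p,r)$,
$$\alpha(p,r)\le\varepsilon\alpha^\sharp(p,r)+M^5\tau(p,Mr)+C\,1_{\{\alpha(p,Mr)>M^{-5}\}}.$$
The second term satisfies $\mathrm{Car}(2)$ by Lemma 6. The third does so by (Q2) and Lemma 1(d). Thus $\|\alpha\|_N\le\frac12\|\alpha\|_N+C'$, with $C'$ independent of $N$. Absorbing the first term and letting $N\to\infty$ gives $[\alpha]_2<\infty$. By (2.3), this completes the proof of **Theorem A**. ∎

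## 6. Proof of Theorem C

We use the stretch automorphism $\Theta(x,y,t)=(x/2,2y,t)$, as in Naor and Young [NY]. It is $2$-bi-Lipschitz, preserves Lebesgue measure, and commutes with vertical translations. It maps the graph of $\phi$ to that of
$$(\Theta\phi)(y,t)=\tfrac12\phi(y/2,t),$$
and preserves (1.1) with the same $\lambda$.

Write $\mathcal C(\phi)=[\operatorname{osc}_\phi]_2$. Since $\operatorname{osc}_\phi(p,r)\le2^5\operatorname{osc}_{\Theta\phi}(\Theta p,2r)$, there is an absolute constant $C_3>1$ with
$$\mathcal C(\phi)\le C_3\,\mathcal C(\Theta\phi).\tag{6.1}$$
By Fubini's theorem, (2.2) and (G1),
$$\operatorname{osc}_\phi(p,r)\lesssim r^{-1}\sup_{0<s\le r}\,\sup_{y,t}|\phi(y,t+s^2)-\phi(y,t)|.\tag{6.2}$$
Condition (1.1) gives $|\phi(y,t+s^2)-\phi(y,t)|\lesssim s$. Thus $\operatorname{osc}_{\Theta^l\phi}\lesssim2^{-l}$ for $l\ge0$, with a constant depending only on $\lambda$. If $\phi$ is smooth and compactly supported, (6.2) also gives $\operatorname{osc}_{\Theta^l\phi}(p,r)\lesssim_\phi2^{-l}\min(r,1/r)$. In that case $\mathcal C(\Theta^l\phi)\to0$ as $l\to\infty$.

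Fix an integer $k\ge1$. By (Q3) and (4.2), there is such a $\phi$ with $\mathcal C(\phi)>kC_3^k$. Let $l$ be the least nonnegative integer with $\mathcal C(\Theta^l\phi)\le k$. By (6.1), $l>k$ and $\mathcal C(\Theta^l\phi)>k/C_3$. Dilating and translating the graph of $\Theta^l\phi$, we obtain $\phi_k$ supported in $\{|y-10k|<1\}$, with
$$|\phi_k|\le1,\qquad k/C_3\le\mathcal C(\phi_k)\le k,\qquad\operatorname{osc}_{\phi_k}\lesssim2^{-k}.$$
For every $\eta>2$ it follows that $[\operatorname{osc}_{\phi_k}]_\eta\lesssim_\eta k2^{-k(\eta-2)}\lesssim_\eta1$.

Put $\phi_*=\sum_k\phi_k$. Two points of its graph either lie on the graph of a single $\phi_k$, or have $y$-coordinates at least $8$ apart and $x$-coordinates at most $2$ apart. So (1.1) holds with constant $\max(\lambda,1/4)$.

By (6.2), the oscillation coefficients of $\phi_*$ and of all the $\phi_k$ are $O(1/r)$. Scales $r\ge1$ therefore contribute $O(1)$ to their Carleson constants. For scales $r\le1$, a covering argument reduces the estimates to balls of radius $R\le1$. The Carleson integral over such a ball depends only on the domain in a slab $\{|y-y_0|\le2\}$.

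On each such slab, $\phi_*$ equals some $\phi_k$. Conversely, on each such slab every $\phi_k$ equals $\phi_*$ or $0$. Hence, for $\eta\ge2$,
$$1+[\operatorname{osc}_{\phi_*}]_\eta\approx_\eta1+\sup_k[\operatorname{osc}_{\phi_k}]_\eta.$$
The right side is finite for $\eta>2$ and infinite for $\eta=2$. By Theorem A, $\mathcal R$ is unbounded on the graph of $\phi_*$. ∎
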